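\documentclass[letterpaper,12pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\let\Re\relax
\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\let\P\relax
\newcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\brac}[1]{\left(#1\right)}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title{Limit profiles for non-reversible spin systems}
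\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent We determine the total variation limit profile of weakly interacting spin systems without assuming reversibility, monotonicity, or any knowledge of the stationary measure. On the torus of any dimension, every sufficiently small translation-invariant, finite-range perturbation of independent spin flips has a Gaussian cutoff profile. The same holds for larger spin spaces under a spectral condition that cannot be dropped. On arbitrary graphs of bounded degree, and with no spectral condition, the total variation distance of a weakly interacting system is asymptotically a universal function of its $L^2$ distance. We also show that rapid mixing alone does not force a Gaussian profile. There is a family of probabilistic cellular automata with positive transition probabilities, all with the same spectrum, whose profile is Gaussian at high noise and non-Gaussian at low noise.
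\end{abstract}

\section{Introduction}

A sequence of Markov chains has \emph{cutoff} if its distance to equilibrium falls from near one to near zero in a time much shorter than the mixing time. The shape of this fall is the \emph{limit profile}. The Gaussian shape found by Diaconis, Graham, and Morrison~\cite{DGM} for the hypercube has since appeared for the exclusion process on tori~\cite{Lac,Chen}, the Bernoulli--Laplace urn~\cite{OTS}, and the high-temperature Curie--Weiss model~\cite{KaP}. Goenka and Prodromidis~\cite{GP} obtained it for the non-reversible multi-urn model of~\cite{GHS} under spectral conditions, and showed that oscillating slow modes can destroy the profile. In all of these models the stationary measure is explicit. In the urn and Curie--Weiss models, the chain also reduces to a diffusion of fixed dimension.

We ask how far the Gaussian profile extends to spatial systems that have neither feature. For the Ising model, Lubetzky and Sly proved cutoff with a bounded window on lattices~\cite{LS1,LS2} and, at sufficiently high temperature, on all graphs of bounded degree~\cite{LS3}. Yang and Sly~\cite{YS} did so for the high-temperature Potts model on the torus. Pedrotti and Salez~\cite{PS} bound the window of a general, possibly non-reversible, chain by a local Poincar\'e constant. These results do not identify the profile. We identify it for weak interactions, and we show that a different answer is possible for strong ones, even when mixing remains fast.

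Formally, fix a finite set $\cS$ with $|\cS|\ge2$ and an irreducible generator $Q$ on $\cS$, with stationary law $\nu$. Let $\gamma_0$ be the least value of $-\Re\lambda$ over its nonzero eigenvalues. The eigenvalues attaining it are \emph{slow}, and $\cX\subseteq\R^\cS$ denotes the space of real functions in the span of their generalized eigenvectors. Let $G=(V,E)$ be a graph with $N$ vertices and degrees at most $\Delta$, and let $B_v$ consist of $v$ and its neighbors. A \emph{spin system of strength at most $\eps$} is a Markov chain on $\cS^V$ with generator
\[
L=\sum_{v\in V}(Q_v+W_v).
\]
Here $Q_v$ acts as $Q$ on the spin at $v$, and $W_v$ is a real matrix acting on the spins in $B_v$, with zero row sums and $\norm{W_v}\le\eps$. Unmarked norms are supremum norms and the associated operator norms. We write $P_t=e^{tL}$. For small $\eps$ there is a unique stationary law $\pi$, and we set
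\[
d_G(t)=\max_{x\in\cS^V}\mathrm d_{\mathrm{TV}}(P_t(x,\cdot),\pi).
\]

Our main theorem concerns the torus $V=\Z_n^d$, where sites at $\ell^\infty$ distance at most $r$ are adjacent and the $W_v$ are translates of one matrix $W$ that does not depend on $n$. We then write $d_n$ for $d_G$, and $\gamma_n$ for the least value of $-\Re\lambda$ over the nonzero eigenvalues of $L$. A \emph{symmetry} is a permutation of $\cS$ that preserves $Q$ and $W$ when applied to all spins at once. The standard normal distribution function is denoted by $\Phi$.

\begin{thm}\label{thm:main}
There is $\eps_0=\eps_0(d,r,Q)>0$ with the following property. Suppose that $\norm W\le\eps_0$ and that
\begin{equation}\label{S}
\text{every linear map of $\cX$ that commutes with all symmetries is scalar.}\tag{S}
\end{equation}
Then $\gamma_n$ converges to some $\gamma>0$, and there is $\kappa\in(0,\infty)$ such that, for every $\theta\in\R$,
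\[
d_n\brac{\frac{d}{2\gamma}\log n+\theta}\xrightarrow[n\to\infty]{}2\Phi\brac{\frac\kappa2e^{-\gamma\theta}}-1.
\]
\end{thm}

Condition~\eqref{S} holds whenever $\dim\cX=1$. In particular, \emph{every} weak translation-invariant, finite-range interaction between two-valued spins has a Gaussian profile. This is so even if the slowest eigenvalues of $L$ are non-real or belong to many different wave vectors.

The Gaussian shape itself needs neither geometry nor \eqref{S}. Our next result also covers synchronous updates in discrete time, that is, probabilistic cellular automata. In that case we fix an irreducible stochastic matrix $K$ on $\cS$ whose second largest eigenvalue modulus is $e^{-\gamma_0}\in(0,1)$. The eigenvalues of that modulus are the slow ones. The one-step kernel is
\[
P_1(x,y)=\prod_{v\in V}\bigl(K(x_v,y_v)+w_v(x_{B_v},y_v)\bigr),
\]
where each factor is a probability distribution in $y_v$, and $\sum_b|w_v(x_{B_v},b)|\le\eps$. In both settings, define $\Sigma_G(t)\ge0$ by
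\[
\Sigma_G(t)^2=\max_x\,\log\sum_y\frac{P_t(x,y)^2}{\pi(y)}.
\]

\begin{thm}\label{thm:graphs}
There is $\eps_0>0$, depending only on $\Delta$ and on $Q$ or $K$, such that
\[
\sup_{t\ge0}\left|d_G(t)-\bigl(2\Phi(\Sigma_G(t)/2)-1\bigr)\right|\xrightarrow[N\to\infty]{}0,
\]
uniformly over all graphs with degrees at most $\Delta$ and all systems of strength at most $\eps_0$.
\end{thm}

One might expect that weak interaction could be replaced by positive transition probabilities together with fast decay of correlations in space and time. Our last result shows that it cannot. Fix $p\in(0,1/2]$. On the nearest-neighbor torus $\Z_n^2$, let each site $v$ carry two signs $a_v,b_v$, as well as signs $j_e$ for the edges $e$ leaving $v$ to the north and east. In one step, the following choices are made independently over all sites and edges:
\begin{equation}\label{eq:pca}
\P\bigl((a_v',b_v')=(a,b)\bigr)=\tfrac14\bigl(1+\tfrac13a_v(a+b)\bigr),
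\qquad \P(j'_{uv}=b_ub_v)=1-p.
\end{equation}
All transition probabilities are positive. The signs $a_v$ evolve independently of each other, and the law after two steps depends on the initial state only through them. Hence the nonzero eigenvalues are powers of $1/3$, whatever the value of $p$. The stationary law is finitely dependent.

\begin{thm}\label{thm:pca}
For every $p\in(0,1/2]$, the automaton \eqref{eq:pca} has cutoff at $t_n=\lfloor\log_3n\rfloor$ with a bounded window. Moreover:
\begin{enumerate}
\item If $p>1/3$, then $d_n(t_n+\theta)=2\Phi(n3^{-t_n-\theta}/\sqrt2)-1+o(1)$ for every $\theta\in\Z$.
\item If $p$ is sufficiently small, there are no $\kappa,\gamma>0$ and no subsequence along which $d_n(t_n+\theta)\to2\Phi(\kappa e^{-\gamma\theta}/2)-1$ for all $\theta\in\Z$.
\end{enumerate}
\end{thm}

Theorems~\ref{thm:main} and~\ref{thm:graphs} are perturbative, and we do not find the largest admissible $\eps_0$. The constant $\kappa$ is given by the limit \eqref{eq:kappa} rather than in closed form. We also do not know whether the behavior in Theorem~\ref{thm:pca} can occur in continuous time with positive rates.

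\subsection{Examples}

\textbf{Kinetic Ising and Potts models.} Suppose that, at rate one, the spin at $v$ is resampled from $\{\pm1\}$ with mean $\tanh(h+\sum_zJ_zx_{v+z})$. Theorem~\ref{thm:main} applies for every field $h$ when the finitely many couplings $J_z$ are small. They may have either sign, and $J_z$ need not equal $J_{-z}$. The theorem also covers any finite-range update rule for two-valued spins run with sufficiently strong noise. For the heat-bath Potts dynamics at high temperature, $\cX$ is the space of mean-zero functions and all permutations of the colors are symmetries, so \eqref{S} holds.\vspace{3pt}

\textbf{An oscillating slow mode.} On $\Z_n$, flip $x_v\in\{\pm1\}$ at rate $\frac12(1-\eps x_v(x_{v+1}-x_{v+2}))$, with $\eps>0$ small. Linear functions are preserved, with eigenvalues $-1+\eps(e^{ik}-e^{2ik})$. The real part is largest when $\cos k=1/4$. Thus the profile is Gaussian with $\gamma=1-9\eps/8$, although the slowest eigenvalues are non-real and their eigenfunctions oscillate in space.\vspace{3pt}

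\textbf{Lattices of urns.} Place an urn of $q$ red or black balls at each site, and give each ball a uniformly random color at rate one. Then $Q$ has the simple eigenvalues $0,-1,\dots,-q$. At a small rate, perform a generalized Bernoulli--Laplace move among the urns in each $B_v$. Theorem~\ref{thm:main} applies for any law of the permutation, including one that depends on the colors drawn.\vspace{3pt}

\textbf{Condition \eqref{S} cannot be dropped.} Take $W=0$ and $Q=U-I$, where $3U$ has rows $(0,3,0)$, $(1,0,2)$, $(2,0,1)$. This matrix is taken from~\cite{GP}, and its slow eigenvalues are $-4/3\pm i\sqrt2/3$. The quantity $e^{8t/3}\max_a\sum_b(e^{tQ}(a,b)-1/3)^2$ is periodic. It equals $2/3$ at $t=0$ and is at least $7/3$ when $\sqrt2t/3=\pi/2$. By Theorem~\ref{thm:graphs}, $d_n(\frac{3d}8\log n)$ does not converge.

\subsection{Proof ideas}

We study the log-likelihood ratio $U_t=\log(P_t(x,\cdot)/\pi)$ directly. A cluster expansion in space and time writes it as a sum of local terms. Every term that survives the division by $\pi$ must stretch from time $0$ to time $t$. Near the mixing time, these terms have size not much larger than $N^{-1/2}$. The third and higher cumulants of $U_t$ are then negligible, which gives Theorem~\ref{thm:graphs}. Space-time expansions for weakly coupled particle systems were developed by Maes and Neto\v cn\'y~\cite{MN}. Our use of long time blocks follows Yarotsky~\cite{Yar}.

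To obtain a limit profile, we need the variance of $U_t$ up to a factor $1+o(1)$, maximized over $x$. The expansion does not provide this, and there is no orthonormal eigenbasis to work with. We first isolate a band of slow modes, in the spirit of Minlos~\cite{Min}. Under \eqref{S}, time evolution on this band agrees with a linear combination of spatial translations. Such a combination is a normal operator on $L^2(\pi)$, although $P_t$ need not be. We transfer this identity to $U_t$ by testing the error against itself. It follows that the rescaled variance is decreasing up to summable errors, and so converges. We never have to find the worst initial state.

In Theorem~\ref{thm:pca}, the edge signs are noisy observations of the products $b_ub_v$ from the previous step. Recovering those earlier signs is the synchronization problem on the grid~\cite{AMMSS}, whose posterior is the random-bond Ising model on Nishimori's line~\cite{Nis}. At low noise, most of them can be recovered up to one global sign. Averaging over that sign puts a hyperbolic cosine into the likelihood ratio. Phase transitions of such hidden layers are familiar from the study of non-Gibbsian measures~\cite{EFHR}.

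\subsubsection*{Organization}

Section~\ref{sec:dynamics} expands the transition kernel and isolates the slow modes. Section~\ref{sec:normal} proves Theorem~\ref{thm:graphs}, and Section~\ref{sec:profile} proves Theorem~\ref{thm:main}. Section~\ref{sec:pca}, which is independent of the others, proves Theorem~\ref{thm:pca}.

\section{Dynamics and slow modes}\label{sec:dynamics}

\subsection{Basic expansions}

We use the theorem of Koteck\'y and Preiss~\cite{KP} in the following form, in which clusters are grouped according to their union.

\begin{prop}\label{prop:KP}
There is $a_0=a_0(\Delta)$ such that the following holds on every finite graph with degrees at most $\Delta+2$. Let $w$ be a complex function on vertex sets which is multiplicative over connected components, with $w(\emptyset)=1$. If $|w(\Gamma)|\le e^{-(a+a_0)|\Gamma|}$ for some $a\ge0$ and all $\Gamma$, then
\[
\sum_\Gamma w(\Gamma)=\exp\Bigl(\sum_{\Gamma\ne\emptyset\ \mathrm{connected}}\phi(\Gamma)\Bigr),
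\qquad|\phi(\Gamma)|\le e^{-a|\Gamma|}.
\]
Here $\phi(\Gamma)$ depends only on the graph induced on $\Gamma$ and, analytically, on the weights of its subsets. It is real when $w$ is real, and it vanishes unless $\Gamma$ is a union of connected sets of nonzero weight.
\end{prop}

We take $a_0\ge1+\log(\Delta+2)$, so that each vertex lies in at most $e^{a_0k}$ connected sets of size $k$. Set $\beta=3a_0+4$. Choose $0<\delta<1/(100\Delta)$ so that every nontrivial single-site mode that is not slow decays at a rate greater than $(1+10\delta)\gamma_0$. We then choose an integer $T$ sufficiently large, and finally $\eps_0$ sufficiently small. Constants $c,C>0$, and those implicit in asymptotic notation, depend only on $\Delta$ and the single-site chain.

Write $K_s$ for $e^{sQ}$ or $K^s$, and $\Pi$ for the matrix with all rows equal to $\nu$. For large $T$,
\[
\norm{K_s-\Pi}\le\rho:=e^{-(1-\delta/2)\gamma_0T}\le1/4\qquad\text{for all }s\ge T.
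\]
For $I\subseteq V$, let $\bar I=\bigcup_{v\in I}B_v$, and let $P^I_s$ be the evolution operator in which only the perturbations indexed by $I$ are kept. Inclusion--exclusion gives
\begin{equation}\label{eq:RI}
P_s=\sum_{I\subseteq V}R_I\otimes K_s^{\otimes(V\setminus\bar I)},
\qquad
R_I\otimes K_s^{\otimes(V\setminus\bar I)}=\sum_{I'\subseteq I}(-1)^{|I\setminus I'|}P_s^{I'}.
\end{equation}
The operator $R_I$ acts on the spins in $\bar I$. It is a tensor product over the components of $\bar I$, and each factor annihilates constants. For $s\le2T$,
\begin{equation}\label{eq:RIbound}
\norm{R_I}\le\eps_1^{|I|},\qquad\eps_1=e^{2T\eps_0}-1.
\end{equation}
Indeed, in continuous time $R_I$ collects the terms of the Dyson series that use exactly the perturbations in $I$. Their norms sum to at most $(e^{s\eps_0}-1)^{|I|}$. In discrete time, expanding the products gives the bound $((1+\eps_0)^s-1)^{|I|}$.

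\begin{lem}\label{lem:block}
For $s\in[T,2T]$, we have $P_s=\sum_{A\subseteq V}M_A\otimes\Pi^{\otimes(V\setminus A)}$. Here $M_A$ is a tensor product over the components of $A$, annihilates constants if $A\ne\emptyset$, and satisfies $\norm{M_A}\le(2\rho)^{|A|}$. It depends only on the perturbations with $B_v\subseteq A$.
\end{lem}

\begin{proof}
Substituting $K_s=\Pi+(K_s-\Pi)$ in \eqref{eq:RI} gives
\[
M_A=\sum_{I\colon\bar I\subseteq A}R_I\otimes(K_s-\Pi)^{\otimes(A\setminus\bar I)}.
\]
By \eqref{eq:RIbound}, its norm is at most $\rho^{|A|}(1+\eps_1\rho^{-\Delta-1})^{|A|}$, which is at most $(2\rho)^{|A|}$ for small $\eps_0$. The other assertions can be read off the formula.
\end{proof}

\subsection{The log-likelihood ratio}

A \emph{potential} is a family $F=(F_A)$ indexed by nonempty connected sets, where $F_A$ is a function of the spins in $A$. We also write $F$ for the function $\sum_AF_A$, and put
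\[
\norm F_*=\max_{v\in V}\sum_{A\ni v}e^{\beta|A|}\norm{F_A}.
\]

\begin{prop}\label{prop:loglik}
There is a real potential $H$ with $\pi=e^H\nu^{\otimes V}$ and $\norm H_*\le1/2$. For every $x$ and $t\ge T$, there is a real potential $U_t=U_t^x$ with
\begin{equation}\label{eq:U}
P_t(x,\cdot)=e^{U_t}\pi,\qquad\norm{U_t}_*\le Ce^{-(1-\delta)\gamma_0t}.
\end{equation}
The terms indexed by $A$ depend only on the graph and the perturbations inside $A$ and, for $U_t$, on $x_A$.
\end{prop}

\begin{proof}
Write $P_t=P_sP_T^{m-1}$ with $s\in[T,2T)$. Number the factors from right to left, so that layer $1$ ends at time $t$ and layer $m$ starts at time $0$. Expand each factor by Lemma~\ref{lem:block}. A choice of sets $A_1,\dots,A_m$ is a subset $\Gamma$ of the Cartesian product of $G$ with the path $\{1,\dots,m\}$. Let $w(\Gamma)$ be the $(x,y)$ entry of the corresponding product of operators, divided by $\nu^{\otimes V}(y)$. Then
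\[
\frac{P_t(x,y)}{\nu^{\otimes V}(y)}=\sum_\Gamma w(\Gamma).
\]

Since $\Pi(a,b)=\nu(b)$, a factor $\Pi$ separates the earlier spin sums at its site from the later ones. Hence $w$ is multiplicative over components. The factors $\nu(y_v)$ with $v\notin A_1$ cancel, so $|w(\Gamma)|\le(2\rho/\min\nu)^{|\Gamma|}$. If $\Gamma\ne\emptyset$ misses layer $1$, then its latest nonempty layer acts on a constant, and $w(\Gamma)=0$. If $\Gamma$ misses layer $m$, then $w(\Gamma)$ does not depend on $x$, $s$, or $m$.

For large $T$, Proposition~\ref{prop:KP} applies with $a=(1-\delta)\gamma_0T+\beta+a_0+3$. Only connected sets meeting layer $1$ contribute to the logarithm. At most $ke^{a_0k}$ such sets of size $k$ have a projection to $V$ containing a given vertex. Thus, after grouping by projection, the sets of size at least $k_0$ give a potential of norm at most
\begin{equation}\label{eq:tail}
\sum_{k\ge k_0}ke^{(a_0+\beta-a)k}\le\tfrac12e^{-(1-\delta)\gamma_0Tk_0}.
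\end{equation}
Letting $m\to\infty$ shows that $P_t(x,\cdot)$ converges to $e^H\nu^{\otimes V}$, where $H$ is the corresponding sum over $V\times\{1,2,\dots\}$. In $\log(P_t(x,\cdot)/\pi)$, the sets contained in the first $m-1$ layers cancel. All remaining sets have size at least $m$, so \eqref{eq:tail} proves \eqref{eq:U}.
\end{proof}

\subsection{Separation of the slow modes}

Decompose $g\colon\cS^V\to\mathbb C$ as $\sum_{A\subseteq V}g^A$, where $g^A=\prod_{v\in A}(I-\Pi_v)\prod_{v\notin A}\Pi_v\,g$. On functions modulo constants, define
\[
\norm g_1=\sum_{A\ne\emptyset}\norm{g^A},\qquad
\norm g_{1,o}=\sum_{A\ne\emptyset}e^{\beta\max_{u\in A}\dist(o,u)}\norm{g^A}.
\]
The second norm is used for functions of the spins in the component of the vertex $o$. For real $g$, we have $\osc g:=\max g-\min g\le2\norm g_1$. A function of $k$ spins satisfies $\norm g_1\le3^k\norm g$, so every potential satisfies
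\begin{equation}\label{eq:compare}
\norm F_1\le N\norm F_*.
\end{equation}

For $h\in\cX$, write $h_v(x)=h(x_v)$. Let $\Theta_0$ be the spectral projection of the unperturbed operator $P_T^\emptyset$ onto the span of these functions. It discards every $g^A$ with $|A|\ge2$ and projects each single-site term onto the slow modes. In particular, $\norm{\Theta_0}_1\le C$.

\begin{lem}\label{lem:slow}
For $s\in[T,2T]$, the operator $P_s$ has norm at most $e^{-(1-\delta)\gamma_0T}$ for both $\norm\cdot_1$ and $\norm\cdot_{1,o}$. Moreover, $P_T$ has a real spectral projection $\Theta$ such that $\norm{\Theta-\Theta_0}_1\to0$ as $\eps_0\to0$, uniformly in the system, and
\begin{align}
\norm{P_t(I-\Theta)}_1&\le Ce^{-(1+8\delta)\gamma_0t}&&\text{for }t\ge T,\label{eq:fast}\\
\norm{P_Tg}_1&\ge e^{-(1+\delta)\gamma_0T}\norm g_1&&\text{if }\Theta g=g.\label{eq:slow}
\end{align}
\end{lem}

\begin{proof}
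We first show that $P_s-P_s^\emptyset$ is small in both norms. It suffices to consider $g=g^A$. The term of \eqref{eq:RI} indexed by $I$ annihilates $g$ unless every component of $\bar I$ meets $A$. In that case, the result has supremum norm at most $\eps_1^{|I|}\rho^{|A\setminus\bar I|}\norm g$, and it has mean zero in each coordinate of $A\setminus\bar I$. Decomposing it in the coordinates of $\bar I$ costs a factor of at most $3^{|\bar I|}$. The distance weight grows by a factor of at most $e^{\beta|\bar I|}$.

Set $\eps_2=\eps_1(3e^\beta/\rho)^{\Delta+1}$. The number of sets $I$ of size $k$ for which $\bar I$ is connected and contains a given vertex is at most $C^k$. Assigning a vertex of $A$ to each component, we find that the terms with $I\ne\emptyset$ multiply the norm of $g$ by at most
\[
\rho^{|A|}\bigl((1+C\eps_2)^{|A|}-1\bigr)\le C\eps_2.
\]
Since $P_s^\emptyset$ has norm at most $\rho$, the first assertion follows.

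For large $T$, the restriction of $P_T^\emptyset$ to $\ker\Theta_0$ has norm at most $e^{-(1+9\delta)\gamma_0T}$. This uses the choice of $\delta$ for $|A|=1$, and the bound $\rho^2$ for $|A|\ge2$. On the range of $\Theta_0$, its inverse has norm at most $e^{(1+\delta/2)\gamma_0T}$. By Neumann series, the resolvent of $P_T^\emptyset$ is bounded on the circle $|z|=e^{-(1+8\delta)\gamma_0T}$, uniformly in $G$. The same is then true of $P_T$, and the two resolvents differ by $O(\eps_2)$.

Let $I-\Theta$ be the Riesz projection of $P_T$ for this circle. The contour integral gives $\norm{\Theta-\Theta_0}_1=O(\eps_2)$ and \eqref{eq:fast}. If $\Theta g=g$, then $P_Tg$ is within $O(\eps_2)\norm g_1$ of $P_T^\emptyset\Theta_0g$, and $\Theta_0g$ is within $O(\eps_2)\norm g_1$ of $g$. This proves \eqref{eq:slow}.
\end{proof}

\section{Convergence to a Gaussian}\label{sec:normal}

We begin with bounds on cumulants under the stationary measure. Covariances of complex functions are understood bilinearly.

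\begin{lem}\label{lem:cumulants}
For complex potentials with $\norm F_*\le1/2$, we have $\pi(e^F)=e^{\cK(F)}$, where
\begin{equation}\label{eq:pressure}
\cK(F)=\sum_{A\ \mathrm{connected}}\psi_A(F),\qquad|\psi_A(F)|\le e^{-(2a_0+2)|A|},
\end{equation}
and $\psi_A$ is an analytic function of $(H_{A'}+F_{A'})_{A'\subseteq A}$. Consequently, if $\norm F_*\le1/4$ and $g$ is a real potential, then
\begin{align}
\Var_\pi g&\le CN\norm g_*^2,\label{eq:var}\\
\cK(F)&=\pi(F)+\tfrac12\Cov_\pi(F,F)+O(N\norm F_*^3),\label{eq:third}\\
\frac{\pi(e^Fg)}{\pi(e^F)}-\pi(g)&=\Cov_\pi(F,g)+O(N\norm F_*^2\norm g_*).\label{eq:response}
\end{align}
\end{lem}

\begin{proof}
Put $F'=H+F$, so that $\norm{F'}_*\le1$. Expand $\prod_{A'}(1+(e^{F'_{A'}}-1))$ and integrate against $\nu^{\otimes V}$. Let $w(A)$ be the sum of the terms in which the chosen sets have union $A$. By independence, $w$ is multiplicative over components. Also,
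\[
|w(A)|\le e^{-\beta|A|}\prod_{A'\subseteq A}\bigl(1+2e^{\beta|A'|}\norm{F'_{A'}}\bigr)\le e^{-(\beta-2)|A|}.
\]
Proposition~\ref{prop:KP} gives \eqref{eq:pressure}, and in particular $|\cK(F)|\le N$. The remaining assertions are Cauchy's estimates for $(z,z')\mapsto\cK(zF+z'g)$.
\end{proof}

For $t\ge T$, define
\[
\sigma_x(t)=\sqrt{\Var_\pi U_t^x},\qquad\sigma(t)=\max_x\sigma_x(t).
\]
By \eqref{eq:U} and \eqref{eq:response}, once $t$ exceeds a constant, every real potential $g$ satisfies
\begin{equation}\label{eq:linear}
P_tg(x)-\pi(g)=\Cov_\pi(U_t^x,g)+O\bigl(Ne^{-2(1-\delta)\gamma_0t}\norm g_*\bigr).
\end{equation}
Together with \eqref{eq:var} and the Cauchy--Schwarz inequality, this gives
\begin{equation}\label{eq:test}
|P_tg(x)-\pi(g)|\le C\bigl(\sqrt N\,\sigma(t)+Ne^{-2(1-\delta)\gamma_0t}\bigr)\norm g_*.
\end{equation}
The next lemma rules out cancellations that would make the system mix too early.

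\begin{lem}\label{lem:lower}
If $t$ is a multiple of $T$ exceeding a constant, then $\sigma(t)\ge c\sqrt Ne^{-(1+5\delta)\gamma_0t}$.
\end{lem}

\begin{proof}
Fix a nonzero $h\in\cX$ and a vertex $o$, and set $m_u=\norm{(P_th_o)^{\{u\}}}$. By \eqref{eq:slow}, we have $\norm{P_t\Theta h_o}_1\ge ce^{-(1+\delta)\gamma_0t}$. Since $\Theta$ is close to $\Theta_0$, the same bound holds for $\Theta_0P_t\Theta h_o$. By \eqref{eq:fast}, it also holds for $\Theta_0P_th_o$. With the weighted bound in Lemma~\ref{lem:slow}, we obtain
\[
\sum_um_u\ge ce^{-(1+\delta)\gamma_0t},\qquad
\sum_ue^{\beta\dist(o,u)}m_u\le Ce^{-(1-\delta)\gamma_0t}.
\]
H\"older's inequality gives
\[
\Bigl(\sum_um_u\Bigr)^3\le\Bigl(\sum_um_u^2\Bigr)\Bigl(\sum_ue^{\beta\dist(o,u)}m_u\Bigr)\Bigl(\sum_ue^{-\beta\dist(o,u)}\Bigr),
\]
and the last factor is at most $2$. The components $g^A$ are orthogonal under $\nu^{\otimes V}$. Hence the variance of $P_th_o$ under that measure is at least $c\sum_um_u^2\ge ce^{-(2+4\delta)\gamma_0t}$.

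Summing over $o$, we find a state $x$ for which the numbers $e_o=P_th_o(x)-\pi(h_o)$ satisfy $\sum_oe_o^2\ge cNe^{-(2+4\delta)\gamma_0t}$. Each $|e_o|$ is at most $Ce^{-(1-\delta)\gamma_0t}$. The claim now follows from \eqref{eq:test} with $g=\sum_oe_oh_o$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graphs}]
Let $t_0$ be the first multiple of $T$ above $2\log N/(5\gamma_0)$. By \eqref{eq:U}, we have $N\norm{U_t^x}_*^3\to0$ uniformly in $x$ and $t\ge t_0$. Apply \eqref{eq:third} to $U_t^x$, for which $\cK(U_t^x)=0$, and then to $zU_t^x$. For each fixed $z\in\mathbb C$, this gives
\begin{equation}\label{eq:mgf}
\cK(zU_t^x)=\tfrac12z(z-1)\sigma_x(t)^2+o(1),
\end{equation}
with the same uniformity.

Consider any sequence of systems, states, and times $t\ge t_0$ along which $N\to\infty$ and $\sigma_x(t)\to\varsigma\in[0,\infty]$. If $\varsigma<\infty$, imaginary values of $z$ in \eqref{eq:mgf} show that $U_t^x\Rightarrow\cN(-\varsigma^2/2,\varsigma^2)$ under $\pi$. The function $u\mapsto(1-e^u)_+$ is bounded and continuous, so
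\[
\mathrm d_{\mathrm{TV}}(P_t(x,\cdot),\pi)=\pi\bigl((1-e^{U_t^x})_+\bigr)\longrightarrow2\Phi(\varsigma/2)-1.
\]
If $\varsigma=\infty$, the same conclusion follows from $\pi(1\wedge e^{U_t^x})\le\pi(e^{U_t^x/2})\to0$. We have proved that
\begin{equation}\label{eq:gauss}
d_G(t)=2\Phi(\sigma(t)/2)-1+o(1)\qquad\text{uniformly in }t\ge t_0.
\end{equation}

Taking $z=2$ in \eqref{eq:mgf} gives $\Sigma_G(t)^2=\sigma(t)^2+o(1)$, which settles the range $t\ge t_0$. By Lemma~\ref{lem:lower}, $\sigma(t_0)\to\infty$. Since $d_G$ and $\Sigma_G$ are nonincreasing, both expressions in the theorem tend to one uniformly for $t\le t_0$.
\end{proof}

\section{The cutoff profile}\label{sec:profile}

We now work in the setting of Theorem~\ref{thm:main}, so that $N=n^d$ and $\Delta=(2r+1)^d-1\ge d$. Let $\tau_z$ denote translation by $z$, with $\tau_zh_v=h_{v+z}$, and fix a nonzero $h\in\cX$. By \eqref{eq:gauss}, it remains to find the asymptotics of
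\[
v_n(t)=\sigma(t)^2/N.
\]
We first describe the dynamics on the slow modes. This is the only use of \eqref{S}.

\begin{lem}\label{lem:band}
There is a semigroup $\mathsf B_s=\sum_zb_s(z)\tau_z$, with real coefficients, such that $P_s\Theta=\mathsf B_s\Theta$ modulo constants. It satisfies
\[
\norm{\mathsf B_s}_{L^2(\pi)\to L^2(\pi)}\le e^{-\gamma_ns}\quad(s\ge0),\qquad
\sum_z|b_s(z)|\le C\quad(T\le s\le2T).
\]
Moreover, $|\gamma_n-\gamma_0|\le\delta\gamma_0$, the sequence $\gamma_n$ converges, and $v_n(t)\ge ce^{-2\gamma_nt}$ for all $t$ exceeding a constant.
\end{lem}

\begin{proof}
Since $\Theta$ and $\Theta_0$ are close, $\Theta$ maps the range of $\Theta_0$ isomorphically onto its own range. It commutes with $L$, with translations, and with symmetries. Thus there are unique linear maps $\ell(z)$ of $\cX$ such that $L\Theta f_0=\sum_z\Theta(\ell(z)f)_z$ for all $f\in\cX$. By uniqueness, they commute with the symmetries, so they are real scalars by \eqref{S}.

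Define $\mathsf B_s=\exp(s\sum_z\ell(z)\tau_z)$. Then $P_s\Theta=\mathsf B_s\Theta$. The eigenvalues of $L$ on the range of $\Theta$ are the Fourier coefficients $\hat\ell(k)$. By Lemma~\ref{lem:slow}, their real parts lie within $\delta\gamma_0$ of $-\gamma_0$, while all other nonzero eigenvalues have real part at most $-(1+8\delta)\gamma_0$. Hence $\gamma_n=-\max_k\Re\hat\ell(k)$. Translations are commuting unitary operators on $L^2(\pi)$, which gives the bound on $\mathsf B_s$.

For real coefficients $e=(e_v)$, write $g_e=\sum_ve_vh_v$. The closeness of $\Theta$ to $\Theta_0$ shows that $\norm{\Theta g_e}_1$ and $\osc(\Theta g_e)$ both lie between $c\norm e_{\ell^1}$ and $C\norm e_{\ell^1}$. Applied to $\Theta g_{b_s}=P_s\Theta h_0$, this bounds $\sum_z|b_s(z)|$. Together with \eqref{eq:fast}, it also yields
\begin{equation}\label{eq:osc}
c\norm{b_t*e}_{\ell^1}-\mathcal E\le\osc(P_tg_e)\le C\norm{b_t*e}_{\ell^1}+\mathcal E,
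\qquad\mathcal E=Ce^{-(1+8\delta)\gamma_0t}\norm e_{\ell^1}.
\end{equation}

Choose $k$ with $\Re\hat\ell(k)=-\gamma_n$, and let $e_v=\cos(k\cdot v+\alpha)$. Then $b_t*e$ is a wave of the same form, with amplitude $e^{-\gamma_nt}$ and a shifted phase. By averaging over $\alpha$, we can arrange that $\norm{b_t*e}_{\ell^1}\ge Ne^{-\gamma_nt}/2$. Since $\norm{g_e}_*\le C$, equations \eqref{eq:osc} and \eqref{eq:test} give the lower bound on $v_n(t)$.

Finally, take $g_e=h_0$. Fourier transformation and Parseval's identity give
\[
e^{-\gamma_nt}\le\norm{b_t}_{\ell^1}\le\sqrt Ne^{-\gamma_nt}.
\]
Hence $\log\osc(P_th_0)=-\gamma_nt+O(\log n)$ for large $t$. Compare the tori of sides $n$ and $n'\in[n,2n]$ at time $t=\sqrt n$, using the same updates near the origin. The rates are bounded and have finite range. The probability that a chain of $m$ successive dependent updates reaches the origin by time $t$ is therefore at most $(Ct)^m/m!$. Taking $m=\lfloor cn\rfloor$ shows that the two oscillations differ by at most $Ce^{-cn}$. Thus $|\gamma_n-\gamma_{n'}|\le Cn^{-1/2}\log n$, and summing over dyadic scales proves convergence.
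\end{proof}

We next remove the dependence on the size of the torus.

\begin{lem}\label{lem:thermo}
For every $t\ge T$, the limit $v(t)=\lim_{n\to\infty}v_n(t)$ exists, and
\[
|v_n(t)-v(t)|\le Cn^{-1}e^{-2(1-\delta)\gamma_0t}.
\]
\end{lem}

\begin{proof}
Put $\eta=e^{-2(1-\delta)\gamma_0t}$. Differentiating $z\mapsto\cK(zU_t^x)$ twice in \eqref{eq:pressure} gives
\[
\sigma_x(t)^2=\sum_{A\ \mathrm{connected}}J_A(x_A),\qquad\sum_{A\ni0}e^{|A|}\norm{J_A}\le C\eta.
\]
By the locality statements in Proposition~\ref{prop:loglik} and Lemma~\ref{lem:cumulants}, this family is translation covariant, and the terms with $r|A|<n/4$ do not depend on $n$. They therefore define an interaction on $\Z^d$.

Let $m_n$ be the maximum over $x$ of the sum of its terms inside a box of side $n$. Terms that cross the boundary of this box, or have $r|A|\ge n/4$, contribute at most $C\eta n^{d-1}$. Hence $|v_n(t)-n^{-d}m_n|\le C\eta/n$. Tile a box of side $n'\ge n$ by boxes of side $n$, leaving a remainder of relative volume $O(n/n')$, and maximize separately on each tile. This gives
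\[
\bigl|(n')^{-d}m_{n'}-n^{-d}m_n\bigr|\le C\eta\brac{\frac1n+\frac n{n'}}.
\]
Letting $n'\to\infty$ proves both assertions.
\end{proof}

The main step is an approximate monotonicity property of the variance.

\begin{prop}\label{prop:monotone}
For every $x$, all $t$ exceeding a constant, and all $s\in[T,2T]$,
\[
e^{\gamma_n(t+s)}\sigma_x(t+s)\le e^{\gamma_nt}\sigma_x(t)+C\sqrt Ne^{-2\delta\gamma_0t}.
\]
\end{prop}

\begin{proof}
The adjoint of $\mathsf B_s$ in $L^2(\pi)$ is $\mathsf B_s^*=\sum_zb_s(z)\tau_{-z}$. By Lemma~\ref{lem:band}, both operators act on potentials with norm at most $C$. Keeping $x$ fixed, consider the potential
\[
D=U_{t+s}^x-\mathsf B_s^*U_t^x,\qquad\norm D_*\le Ce^{-(1-\delta)\gamma_0t}.
\]
Let $g$ be a real potential and set $f=P_t(P_s-\mathsf B_s)g$. Apply \eqref{eq:linear} to $g$ at time $t+s$ and to $\mathsf B_sg$ at time $t$. Subtracting gives
\[
\Cov_\pi(D,g)=f(x)-\pi(f)+O\bigl(Ne^{-2(1-\delta)\gamma_0t}\norm g_*\bigr).
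\]
Modulo constants, $f=(P_s-\mathsf B_s)P_t(I-\Theta)g$. Thus \eqref{eq:fast} and \eqref{eq:compare} imply
\[
|\Cov_\pi(D,g)|\le CNe^{-(1+8\delta)\gamma_0t}\norm g_*.
\]
Choosing $g=D$, we obtain $\Var_\pi D\le CNe^{-(2+7\delta)\gamma_0t}$.

The operator $\mathsf B_s^*$ preserves constants and functions of mean zero, and its norm on $L^2(\pi)$ is at most $e^{-\gamma_ns}$. By the triangle inequality,
\[
\sigma_x(t+s)\le e^{-\gamma_ns}\sigma_x(t)+C\sqrt Ne^{-(1+3\delta)\gamma_0t}.
\]
Multiply by $e^{\gamma_n(t+s)}$ and use $\gamma_n\le(1+\delta)\gamma_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\gamma=\lim_n\gamma_n$. Every interval of length at least $T$ is a union of consecutive intervals with lengths in $[T,2T]$. Iterate Proposition~\ref{prop:monotone}, maximize over $x$, and let $n\to\infty$. For large $t$ and all $t'\ge t+T$, we obtain
\[
e^{\gamma t'}\sqrt{v(t')}\le e^{\gamma t}\sqrt{v(t)}+Ce^{-2\delta\gamma_0t}.
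\]
Taking the upper limit in $t'$ and then the lower limit in $t$ shows that
\begin{equation}\label{eq:kappa}
\kappa=\lim_{t\to\infty}e^{\gamma t}\sqrt{v(t)}
\end{equation}
exists and is finite. It is positive by Lemma~\ref{lem:band}.

Now let $t=(\log N)/(2\gamma)+\theta$. Since $\gamma\le(1+\delta)\gamma_0$, this time exceeds $t_0$ for large $n$, and $Ne^{-2(1-\delta)\gamma_0t}=O_\theta(N^{2\delta})$. The last quantity is $o(n)$ because $\delta<1/(100d)$. Lemma~\ref{lem:thermo} and \eqref{eq:kappa} therefore give
\[
\sigma(t)^2=Nv(t)+o(1)\longrightarrow\kappa^2e^{-2\gamma\theta}.
\]
The theorem follows from \eqref{eq:gauss}.
\end{proof}

\section{A non-Gaussian profile}\label{sec:pca}

We turn to the automaton \eqref{eq:pca}, for which $N=n^2$. Changing the signs of $a_v$, $b_v$, and all edge variables incident to $v$ commutes with the dynamics. So, for $t\ge2$, all initial states give the same distance to stationarity, and we may start with $a\equiv1$.

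Write $(a,b,j)$ for the state at time $t$, and $\zeta$ for the $b$-coordinates at time $t-1$. The triples $(a_v,b_v,\zeta_v)$ are independent. Summing over the $a$-coordinates at time $t-1$ shows that their joint density with respect to the uniform measure is
\[
F=\prod_v\bigl(1+3^{-t}(a_v+b_v+3\zeta_v)\bigr).
\]
In stationarity, $(a,b,\zeta)$ is uniform. In both cases $j_{uv}=\zeta_u\zeta_v\xi_{uv}$, where the independent signs $\xi_e$ equal $-1$ with probability $p$. Taking all expectations in stationarity, we have
\[
d_n(t)=\E(1-f)_+,\qquad f=\E[F\mid a,b,j].
\]

We compare $f$ with the likelihood ratios
\[
f_{\mathrm{lo}}=\E[F\mid a,b],\qquad f_{\mathrm{hi}}=\E[F\mid a,b,\{\zeta,-\zeta\}].
\]
Note that $f=\E[f_{\mathrm{hi}}\mid a,b,j]$ and $f_{\mathrm{lo}}=\E[f\mid a,b]$. Put $z=n3^{-t}$, and let $Z_1,Z_2$ be independent standard normal variables. A second-order expansion of $\log F$ and the central limit theorem give, uniformly for bounded $z$,
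\begin{equation}\label{eq:extremes}
\E(1-f_{\mathrm{lo}})_+=2\Phi(z/\sqrt2)-1+o(1),\qquad\E(1-f_{\mathrm{hi}})_+=\Psi(z)+o(1),
\end{equation}
where
\[
\Psi(z)=\E\Bigl(1-e^{\sqrt2zZ_1-z^2}\,e^{-9z^2/2}\cosh(3zZ_2)\Bigr)_+.
\]

\begin{lem}\label{lem:overlap}
If $p>1/3$, then $\E(f-f_{\mathrm{lo}})^2\to0$ uniformly for bounded $z$. If $p$ is small, then $\E(f-f_{\mathrm{hi}})^2\le C\sqrt p+o(1)$ uniformly for $z\le3$, where $C$ is absolute.
\end{lem}

\begin{proof}
For a set of edges $E'$, put $f'=\E[F\mid a,b,j_{E'}]$. Let $\zeta'$ be a conditionally independent copy of $\zeta$ given $j_{E'}$, and set $\omega_v=\zeta_v\zeta_v'$ and $q=N^{-1}\sum_v\omega_v$. Given $(\zeta,\xi)$, the law of $\omega$ is proportional to
\begin{equation}\label{eq:nishimori}
\prod_{uv\in E'}\brac{\frac{1-p}p}^{\xi_{uv}\omega_u\omega_v/2}.
\end{equation}
In particular, $\omega$ is independent of $\zeta$, and $q$ is symmetric. Averaging over $a$, $b$, and $\zeta$ gives, for bounded $z$,
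\begin{equation}\label{eq:second}
\E(f')^2=\E\prod_v\bigl(1+9^{-t}(2+9\omega_v)\bigr)=e^{2z^2}\E\cosh(9z^2q)+o(1).
\end{equation}
The same calculation gives $\E f_{\mathrm{lo}}^2=e^{2z^2}+o(1)$ and $\E f_{\mathrm{hi}}^2=e^{2z^2}\cosh(9z^2)+o(1)$.

Suppose that $p>1/3$, and let $E'$ consist of all edges. Open each edge with $\xi_{uv}\omega_u\omega_v=1$ independently with probability $p'=1-p/(1-p)<1/2$. Given $\xi$ and the open edges, the law of $\omega$ is invariant under flipping any open cluster. Hence $|\E\omega_u\omega_v|$ is at most the probability that $u$ and $v$ are connected. The open edges are dominated by Bernoulli percolation with parameter $p'$, which is subcritical on $\Z^2$. Therefore $\E q^2\to0$. The first assertion follows from \eqref{eq:second} and the orthogonality of conditional expectations.

For the second assertion, let $E'$ be the edge set of the $n\times n$ planar grid, without the edges that wrap around. Fix a cut $\mathcal C$ of this grid with $m$ edges. Flipping $\omega$ on one side of the cut in \eqref{eq:nishimori} shows that
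\[
\P(\omega_u\ne\omega_v\text{ for all }uv\in\mathcal C\mid\xi)
\le\min\Bigl\{1,\prod_{e\in\mathcal C}\Bigl(\frac p{1-p}\Bigr)^{\xi_e}\Bigr\}
\le\prod_{e\in\mathcal C}\Bigl(\frac p{1-p}\Bigr)^{\xi_e/2}.
\]
The right-hand side has mean $(2\sqrt{p(1-p)})^m$.

If $\omega_u\ne\omega_v$, then the edges across which $\omega$ changes sign contain a minimal cut separating $u$ from $v$. Such a cut with $m$ edges is a dual path or cycle passing within distance $m$ of $u$ or $v$, so there are at most $Cm^23^m$ choices. For small $p$, summing over $m$ gives $\P(\omega_u\ne\omega_v)\le C\sqrt p$. Thus $\E(1-q^2)\le C\sqrt p$. By \eqref{eq:second}, for $z\le3$,
\[
\E(f_{\mathrm{hi}}-f)^2\le\E f_{\mathrm{hi}}^2-\E(f')^2\le C\sqrt p+o(1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pca}]
By Jensen's inequality, $d_n(t)$ lies between the two quantities in \eqref{eq:extremes}. The first limit tends to one as $z\to\infty$, and the second tends to zero as $z\to0$. This proves cutoff with a bounded window. Part~1 follows from Lemma~\ref{lem:overlap}.

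For part~2, let $Y=e^{-9z^2/2}\cosh(3zZ_2)$. Then $\E Y=1$, and $\E|Y-1|=O(z^2)$ as $z\to0$. For $z>0$, the function $y\mapsto\E(1-ye^{\sqrt2zZ_1-z^2})_+$ is strictly convex and $1$-Lipschitz on $(0,\infty)$. Define $c(z)$ by $\Psi(z)=2\Phi(c(z)z)-1$. It follows that $c$ is continuous, that $c(z)>1/\sqrt2$ for all $z>0$, and that $c(z)\to1/\sqrt2$ as $z\to0$. We can therefore fix an integer $k\ge1$ such that
\begin{equation}\label{eq:curved}
\inf_{z\in[1,3]}\bigl(\log c(z)-2\log c(3^{-k}z)+\log c(3^{-2k}z)\bigr)>0.
\end{equation}

Set $\lambda_n(\theta)=\log\Phi^{-1}\bigl((1+d_n(t_n+\theta))/2\bigr)$. By Lemma~\ref{lem:overlap} and \eqref{eq:extremes},
\[
|d_n(t)-\Psi(n3^{-t})|\le Cp^{1/4}+o(1)\qquad\text{for }t\ge t_n.
\]
Since $n3^{-t_n}\in[1,3]$, uniform continuity and \eqref{eq:curved} show that, for all sufficiently small $p$,
\[
\liminf_{n\to\infty}\bigl(\lambda_n(0)-2\lambda_n(k)+\lambda_n(2k)\bigr)>0.
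\]
Along a subsequence with a Gaussian profile, $\lambda_n(\theta)$ would converge to the affine function $\log(\kappa/2)-\gamma\theta$, whose second differences vanish. No such subsequence exists.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AMMSS} E.~Abbe, L.~Massouli\'e, A.~Montanari, A.~Sly, and N.~Srivastava, \emph{Group synchronization on grids}, Math. Stat. Learn. \textbf{1} (2018).

\bibitem{Chen} J.~P.~Chen, \emph{Canonical local equilibrium and cutoff profiles for the symmetric exclusion process on discrete tori}, arXiv:2609.10304 (2026).

\bibitem{DGM} P.~Diaconis, R.~L.~Graham, and J.~A.~Morrison, \emph{Asymptotic analysis of a random walk on a hypercube with many dimensions}, Random Structures Algorithms \textbf{1} (1990).

\bibitem{EFHR} A.~C.~D.~van Enter, R.~Fern\'andez, F.~den Hollander, and F.~Redig, \emph{Possible loss and recovery of Gibbsianness during the stochastic evolution of Gibbs measures}, Comm. Math. Phys. \textbf{226} (2002).

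\bibitem{GHS} R.~Goenka, J.~Hermon, and D.~Schmid, \emph{Cutoff for generalised Bernoulli--Laplace urn models}, arXiv:2511.10630 (2025).

\bibitem{GP} R.~Goenka and K.-I.~Prodromidis, \emph{Cutoff profile for the balanced generalized Bernoulli--Laplace model}, arXiv:2610.28550 (2026).

\bibitem{KaP} Karageorgiou and Prodromidis, work on the limit profile of the high-temperature Curie--Weiss model, as cited in~\cite{GP}.

\bibitem{KP} R.~Koteck\'y and D.~Preiss, \emph{Cluster expansion for abstract polymer models}, Comm. Math. Phys. \textbf{103} (1986), 491--498.

\bibitem{Lac} H.~Lacoin, \emph{The cutoff profile for the simple exclusion process on the circle}, Ann. Probab. \textbf{44} (2016).

\bibitem{LS1} E.~Lubetzky and A.~Sly, \emph{Cutoff for the Ising model on the lattice}, Invent. Math. \textbf{191} (2013).

\bibitem{LS2} E.~Lubetzky and A.~Sly, \emph{Information percolation and cutoff for the stochastic Ising model}, J. Amer. Math. Soc. \textbf{29} (2016).

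\bibitem{LS3} E.~Lubetzky and A.~Sly, \emph{Universality of cutoff for the Ising model}, Ann. Probab. \textbf{45} (2017).

\bibitem{MN} C.~Maes and K.~Neto\v cn\'y, \emph{Spacetime expansions for weakly coupled interacting particle systems}, J. Phys. A \textbf{35} (2002).

\bibitem{Min} R.~A.~Minlos, \emph{Invariant subspaces of the stochastic Ising high temperature dynamics}, Markov Process. Related Fields \textbf{2} (1996).

\bibitem{Nis} H.~Nishimori, \emph{Internal energy, specific heat and correlation function of the bond-random Ising model}, Progr. Theoret. Phys. \textbf{66} (1981).

\bibitem{OTS} S.~Olesker-Taylor and D.~Schmid, \emph{Limit profile for the Bernoulli--Laplace urn} (2026).

\bibitem{PS} F.~Pedrotti and J.~Salez, \emph{The local product condition implies cutoff}, arXiv:2607.05345 (2026).

\bibitem{YS} S.~Yang and A.~Sly, \emph{Information percolation and cutoff for Potts Glauber dynamics}, arXiv:2608.26259 (2026).

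\bibitem{Yar} D.~A.~Yarotsky, \emph{Ground states in relatively bounded quantum perturbations of classical lattice systems}, Comm. Math. Phys. \textbf{261} (2006).

\end{thebibliography}

\end{document}
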